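\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{problem}{Rank versus Genus Problem for Arithmetic Manifolds}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title{On rank and Heegaard genus of arithmetic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Waldhausen asked whether the rank of the fundamental group of a 3-manifold equals its Heegaard genus, and Li found hyperbolic counterexamples. We show that the equality also fails for arithmetic hyperbolic 3-manifolds. Our examples are cyclic covers of one cusped manifold, commensurable with the Bianchi orbifold of $\mathbb{Q}(\sqrt{-7})$. Their genus exceeds their rank by an amount proportional to their volume.
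\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} $r(M)$ of a compact, orientable 3-manifold $M$ is the least number of generators of $\pi_1(M)$. The \emph{Heegaard genus} $g(M)$ is the least genus of a surface that divides $M$ into two compression bodies. For a cusped hyperbolic manifold, both terms refer to its compact core.

Waldhausen \cite{Wa} asked whether the two numbers agree. Boileau and Zieschang \cite{BZ} found Seifert fibered spaces with $r<g$, and Schultens and Weidmann \cite{SW} found graph manifolds with $g-r$ arbitrarily large. Li \cite{Li} then did the same for closed hyperbolic manifolds. His examples are assembled using sufficiently complicated gluing maps, and this gives no control over arithmeticity.

Arithmetic manifolds have a special place in this subject, with evidence on both sides. Ab\'ert and Nikolov \cite{AN} showed that towers of arithmetic manifolds would contain counterexamples if their fundamental groups had fixed price. On the other hand, Zevenbergen \cite{Ze} recently proved that $r=g$ for all but finitely many closed arithmetic hyperbolic 3-manifolds of each rank. To our knowledge, no unconditional arithmetic counterexample has appeared, either closed or cusped.

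\begin{problem}
Is there an arithmetic hyperbolic 3-manifold whose rank is smaller than its Heegaard genus?
\end{problem}

We answer this with cusped manifolds. Put $\omega=(1+\sqrt{-7})/2$ and $\OO=\mathbb{Z}[\omega]$.

\begin{maintheorem}
There are an orientable hyperbolic 3-manifold $M_1$, whose fundamental group is a finite index subgroup of $\PGL_2(\OO)$, an integer $R>0$, and $n$-fold cyclic covers $M_n\to M_1$ such that for all $n\geq 1$
\[ r(M_n)\leq Rn+12, \qquad g(M_n)\geq \Big(R+\frac12\Big)n+1. \]
In particular, the $M_n$ are arithmetic and $g(M_n)-r(M_n)\geq n/2-11$.
\end{maintheorem}

A Heegaard surface is allowed to separate the cusps in any way. Hence the lower bound also holds if one of the compression bodies is required to be a handlebody. The proof uses the cusps, and the problem for closed arithmetic manifolds is not settled here.

\subsection{The key new idea}\ \\

We glue $M_n$ from two kinds of blocks along thrice-punctured spheres. One kind is the exterior of a rational tangle. Its group is generated by two meridians, and one of these can be obtained at no cost by sliding a known meridian along a cusp. The arc of the slide can be used a second time to generate other blocks. Economies that come from conjugate meridians also appear in \cite{Li}.

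A generating set may use any collection of such arcs. For a Heegaard splitting of the same efficiency, we show that the arcs become \emph{disjoint} annuli in a collar of the cusp. They therefore form a non-crossing matching. Moreover, a meridian can only be slid from a block that has already been reached. We arrange the blocks along two cusps so that every pair of non-crossing matchings makes some block wait for itself.

\subsection{Plan of the proof}\ \\

Section \ref{s:prelim} collects background. The manifolds are constructed in Section \ref{s:construction}. In Section \ref{s:properties} we prove that they are arithmetic and bound their rank. In Section \ref{s:sweep} we turn a Heegaard splitting into a sweepout whose handles lie inside the blocks, and describe what the sweepout does near a cusp. The genus bound is proved in Section \ref{s:main}.

\section{Preliminaries}\label{s:prelim}

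\subsection{Heegaard splittings}
A Heegaard surface is \emph{strongly irreducible} if it compresses to both sides and any two compressing disks on opposite sides meet. We use the following two results.

\begin{thm}[Scharlemann--Thompson \cite{ST}, Scharlemann--Schultens \cite{SS}]\label{untel}
Let $M$ be compact, orientable and irreducible with incompressible boundary, and let $S$ be a Heegaard surface of minimal genus. There is a closed incompressible surface $F$, possibly empty or disconnected, that cuts $M$ into submanifolds $V_1\cup_{S_1}W_1,\dots,V_m\cup_{S_m}W_m$ with the following properties. The $V_i$ and $W_i$ are compression bodies, and each $S_i$ is strongly irreducible. Each component of $F$ lies between some $W_i$ and some $V_j$ with $i<j$. Finally, $\chi(S)=\sum\chi(S_i)-\chi(F)$.
\end{thm}

\begin{thm}[Schultens \cite{Sc}; see also {\cite[Corollary 3.8]{Ba}}]\label{position}
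In a compact, orientable, irreducible 3-manifold, a strongly irreducible Heegaard surface can be isotoped to meet a given properly embedded incompressible surface only in curves that are essential in both surfaces.
\end{thm}

\subsection{Blocks}
A \emph{block} is an oriented finite volume hyperbolic 3-manifold whose boundary consists of totally geodesic thrice-punctured spheres, and whose cusps have rank one. We truncate the cusps, so that the boundary becomes a union of \emph{pants} and \emph{annuli}. The boundary circles of the pants are called \emph{cuffs}.

The cores of the annuli generate pairwise non-conjugate maximal parabolic subgroups. Consequently, a properly embedded annulus whose boundary consists of such cores is parallel into one annulus of the block.

Every bijection between the cuffs of two pants is induced by an orientation-reversing isometry. Gluing all the pants of finitely many blocks in pairs by such isometries gives an oriented, complete, finite volume hyperbolic manifold, as in Adams \cite{Ad}. Each of its boundary tori is a cyclic union of annuli. We foliate these tori by circles parallel to the cuffs, and call the circles \emph{fibers}.

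\subsection{Lattices}\label{ss:lattice}
The ring $\OO$ is a principal ideal domain, and
\[ \omega\bar\omega=2,\qquad \omega+\bar\omega=1,\qquad \omega^2=\omega-2 . \]
Both $\omega$ and $\bar\omega$ are primes with residue field $\mathbb{F}_2$. A \emph{lattice} is the $\OO$-span of a basis of $\mathbb{C}^2$, considered up to scalars. Its stabilizer in $\PGL_2(\mathbb{C})$ is conjugate to $\PGL_2(\OO)$.

Write $T_w(x)=x+\det(w,x)\,w$ for $w\in\mathbb{C}^2$. Then $\operatorname{tr}(T_wT_{w'})=2-\det(w,w')^2$. Let $\widetilde P\subset\mathbb{H}^3$ be a lift of a pants. Its group is generated by two cuffs $T_w$ and $T_{w'}$ with $\det(w,w')=\pm2$, and the three cuffs have fixed points $[w]$, $[w']$ and $[w+w']$. Set
\[ \Lambda(\widetilde P)=\OO w+\OO w' . \]
In the basis $w,w'$ the group is the level two subgroup of $\mathrm{PSL}_2(\mathbb{Z})$, whose normalizer is $\PGL_2(\mathbb{Z})$. So the lattice $\Lambda=\Lambda(\widetilde P)$ does not depend on the choices. Moreover, each cuff determines a line in $\Lambda/\omega\Lambda$ and a line in $\Lambda/\bar\omega\Lambda$.

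\section{Construction of the 3-manifolds}\label{s:construction}

Each annulus, and hence each cuff, will carry the label $\alpha$, the label $\beta$, both labels, or neither. A pants is \emph{ordinary} if one cuff is labelled $\alpha$, another is labelled $\beta$, and the third is unlabelled. It is \emph{special} if one cuff has both labels and the other two are unlabelled. All gluings will preserve labels.\\

\textbf{Step I}: \textit{The tangle blocks $G_\alpha$ and $G_\beta$.}

Let $G$ be the exterior, in a ball, of two horizontal strands with three half twists. Its annuli are the two tubes around the strands and a neighborhood of the horizontal equator. Each of them joins the lower pants to the upper pants.

The group $\pi_1(G)$ is free on the meridians $u$ and $v$ at the upper left and lower left ends. The meridians at the lower right and upper right ends are
\[ c=(uv)u(uv)^{-1},\qquad c'=(uvu)v(uvu)^{-1}. \]
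The pants groups are $\langle c,v\rangle$ and $\langle u,c'\rangle$, and the equator is $e=cv^{-1}=(c')^{-1}u$. We call the two tubes \emph{soft} and the equatorial annulus \emph{hard}. Any two of $u,v,e$ generate $H_1(G)$, and
\begin{equation}\label{trefoil}
\pi_1(G)/\langle\langle e\rangle\rangle=\langle u,v\mid uvu=vuv\rangle
\end{equation}
is the trefoil group.

By Thurston's hyperbolization theorem for pared manifolds \cite{Mo}, $G$ has a geometrically finite structure in which $u,v,e$ are parabolic. Its convex core is a block. (The group is one of the cusp groups on the boundary of the Riley slice \cite{KS}.) Normalize
\[ u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0\\ \rho&1\end{pmatrix}. \]
Then $\operatorname{tr}e=2-\rho(1+\rho)^2$ must be $\pm2$. The solutions $\rho=0,\pm1$ do not give a free group of rank two. The remaining solutions are the roots $\omega^2$ and $\bar\omega^2$ of $\rho^2+3\rho+4$.

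Let $G_\beta$ be the block with $\rho=\omega^2$, with the annulus of $e$ labelled $\beta$ and the annulus of $v$ labelled $\alpha$. Let $G_\alpha$ be its mirror image, with the labels exchanged. The annulus of $u$ is unlabelled in both. Thus the subscript is the label of the hard annulus, and all the pants are ordinary.\\

\textbf{Step II}: \textit{The block $B$.}

Let $\Pi$ be the ideal triangular prism with triangular faces $(\infty,0,1)$ and $(\omega,\frac{\omega}{2},\frac{1+\omega}{2})$, where corresponding vertices are joined by lateral edges. This is the cell of the well-known tessellation associated with $\PGL_2(\OO)$; see Hatcher \cite{Ha}. It has all twelve symmetries of a triangular prism. Its rotation group is generated by
\[ z\mapsto \frac{1}{1-z},\qquad z\mapsto\frac{\omega z+\bar\omega}{z-\omega}, \]
which lie in $\PGL_2(\OO)$. The side $(\infty,0,\frac\omega2,\omega)$ is a regular ideal square. The map $z\mapsto\omega-z$, also in $\PGL_2(\OO)$, carries $\Pi$ to a prism on the other side of this square, and exchanges the lateral and non-lateral edges of the square.

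Let $\Delta$ be a triangle with vertex set $\mathbb{Z}/3$. The boundary of $\Delta\times\Delta$ is made of six prisms. Realize each as a copy of $\Pi$ and glue them along the nine squares, leaving the triangular faces unglued. Call the result $B$. Adjacent prisms meet in the way just described, so every prism of the universal cover $\widetilde B$ is a translate of $\Pi$ by $\PGL_2(\OO)$.

Each edge of $B$ is lateral in one prism and non-lateral in two. The three dihedral angles are the angles of the Euclidean triangle $(0,1,\omega)$, and so they add up to $\pi$. Hence $B$ is a block. It has six pants: the \emph{row} $k$ is the double of $\{k\}\times\Delta$, and the \emph{column} $l$ is the double of $\Delta\times\{l\}$. The vertex $(k,l)$ gives an annulus joining row $k$ to column $l$.

The vertices of $\Pi$ are represented by the vectors
\[ (1,0),\ (0,1),\ (1,1);\qquad (\omega,1),\ (1,\bar\omega),\ (\omega-1,\omega). \]
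The two ends of each edge have determinant $\pm1$. Therefore reduction modulo $\omega$ and reduction modulo $\bar\omega$ are proper 3-colorings of the vertices of $\widetilde B$. They differ on $\Pi$, since $0$ and $\omega$ agree only modulo $\omega$. Up to renaming colors, a prism has just two proper 3-colorings, given by $k-l$ and $k+l$, and each is determined by its restriction to any square. So, after replacing $l$ by $-l$ if necessary, the following holds throughout $\widetilde B$:
\begin{equation}\label{colors}
\text{a vertex is determined mod $\omega$ by $k-l$, and mod $\bar\omega$ by $k+l$.}
\end{equation}

Give the annulus $(k,l)$ the label $\alpha$ if $k=l$, and the label $\beta$ if $k=-l$. Row $0$ and column $0$ are special, and the other four pants are ordinary. The \emph{inputs} of $B$ are column $0$ and rows $1,2$. The \emph{outputs} are row $0$ and columns $1,2$. The unlabelled annuli $(1,0)$ and $(2,0)$ join the ordinary inputs to the special input; we call them the \emph{gaps} of $B$. The other two unlabelled annuli join the ordinary outputs to the special output.\\

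\textbf{Step III}: \textit{The switch.}

A \emph{pair} is a copy of $G_\alpha$ followed by a copy of $G_\beta$, glued along one pants. Take two copies $B'$ and $B''$ of $B$, and glue the special output of $B'$ to the special input of $B''$. Attach a pair before each ordinary input of $B'$, and a pair after each ordinary output of $B'$. The result is a \emph{switch}.

A switch has five inputs and five outputs. On each side one of them is special, two are \emph{service} pants belonging to the pairs, and two are \emph{working} pants belonging to $B''$. The $\alpha$-annuli of $B''$ match the working inputs with the working outputs in one way, and the $\beta$-annuli match them in the other way.\\

\textbf{Step IV}: \textit{The module $N$ and the manifolds $M_n$.}

For $0\leq i\leq 9$, let $b_i,u_i,d_i,m_i'$ be copies of $G_\alpha$, and let $b_i',u_i',d_i',m_i$ be copies of $G_\beta$. The forty blocks named by $b$ or $u$ are \emph{sources}. The forty named by $d$ or $m$ are \emph{sinks}. Let $\sigma$ be the permutation $(1\,3)(4\,6)(7\,9)$, and put
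\[ s_0=u_0',\quad s_i=b_i',\qquad\quad s_0'=u_0,\quad s_i'=b_{\sigma(i)}\qquad(1\leq i\leq9). \]
Consider the following two cyclic words and two linear words:
\begin{align*}
K&=(\,b_0,\ m_0,s_0,\ m_1,s_1,\ \dots,\ m_9,s_9,\ d_9,b_9,\ \dots,\ d_1,b_1,\ d_0\,),\\
K'&=(\,b_0',\ m_0',s_0',\ m_1',s_1',\ \dots,\ m_9',s_9',\ d_9',b_9',\ \dots,\ d_1',b_1',\ d_0'\,),\\
Z&=m_0,b_0,\ m_1,u_1,\ \dots,\ m_9,u_9,\ d_0,u_0',\ \dots,\ d_9,u_9',\\
Z'&=m_0',b_0',\ m_1',u_1',\ \dots,\ m_9',u_9',\ d_0',u_0,\ \dots,\ d_9',u_9 .
\end{align*}
Sources and sinks alternate in each word. Every block occurs exactly once in $K$ and $Z'$ together, and exactly once in $K'$ and $Z$ together. We will connect the $\alpha$-annuli according to $K$ and $Z'$, and the $\beta$-annuli according to $K'$ and $Z$.

Let $I$ consist of the eighty pants of the sources and one extra ordinary pants, the \emph{entrance}. Let $J$ consist of the eighty pants of the sinks and one extra ordinary pants, the \emph{exit}. For any two consecutive letters of $K$ or $Z'$, match an unused pants of the source with an unused pants of the sink. Match the entrance with the remaining pants of the first letter of $Z'$, and the exit with that of the last letter. This defines a bijection $f_\alpha\colon I\to J$. Define $f_\beta$ from $K'$ and $Z$ in the same way.

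Picture a wire running from each $P\in I$ to $f_\alpha(P)$. Passing two wires through the working pants of a switch leaves their $\alpha$-cuffs in place and exchanges their $\beta$-cuffs. Since transpositions generate the symmetric group, we can insert a sequence of $q\geq1$ switches so that the $\beta$-cuffs are connected according to $f_\beta$. Glue pants along the wires. Also glue the special and service outputs of each switch to the corresponding inputs of the next.

The result is a connected manifold $N$, the \emph{module}. It has four inputs, namely the entrance, two service pants and one special pants, and it has four corresponding outputs. It contains $2R$ tangle blocks, where
\[ R=40+4q. \]
The cyclic words give two boundary tori of $N$, which we again call $K$ and $K'$. Along $K$, the annuli of the $b_i$ and $d_i$ are hard, those of the $s_i$ and $m_i$ are soft, and all other annuli belong to copies of $B$. The same holds for $K'$ with primes.

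Let $M_n$ be obtained from $n$ copies of $N$ by gluing the outputs of each to the inputs of the next, cyclically and always by the same maps. It is an $n$-fold cyclic cover of $M_1$.

\section{Properties of the constructed manifolds}\label{s:properties}

\begin{lem}[Arithmeticity]\label{arith}
The group $\pi_1(M_n)$ is conjugate to a finite index subgroup of $\PGL_2(\OO)$.
\end{lem}

\begin{proof}
For a lift $\widetilde P$ of a pants, let $\Lambda^*(\widetilde P)\subset\Lambda(\widetilde P)$ consist of the vectors that lie on the line of the $\alpha$-cuff modulo $\omega$ and on the line of the $\beta$-cuff modulo $\bar\omega$. We claim that $\Lambda^*$ is the same for all pants in the universal cover of any one block.

In $\widetilde B$, every boundary triangle is a $\PGL_2(\OO)$-translate of $(\infty,0,1)$. So $\Lambda=\OO^2$ for every pants, and the claim follows from (\ref{colors}).

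In $G_\beta$ we have $1+\rho=-\bar\omega$, and multiplying out gives
\[ v^{-1}=T_{(0,\omega)},\qquad c=T_{(-\bar\omega,\omega^2)},\qquad u=T_{(1,0)},\qquad (c')^{-1}=T_{(\omega^2,-2)}. \]
For the lower pants, $\Lambda=\{(\bar\omega x,\omega y)\mid x,y\in\OO\}$. In the coordinates $(x,y)$, the $\alpha$-cuff is $(0,1)$ and the $\beta$-cuff is $(-1,\omega+1)$. The conditions defining $\Lambda^*$ are thus $\omega\mid x$ and $\bar\omega\mid y$, so $\Lambda^*=2\OO^2$.

For the upper pants, $\Lambda=\{(x,2y)\mid x,y\in\OO\}$. The $\alpha$-cuff is $(\omega^2,-1)$ and the $\beta$-cuff is $(\omega^2+1,-1)$. The conditions are $\omega\mid x$ and $\bar\omega\mid x$, so again $\Lambda^*=2\OO^2$. This lattice is preserved by $u$ and $v$, which proves the claim for $G_\beta$. Complex conjugation gives the claim for $G_\alpha$.

The gluings preserve labels, so $\Lambda^*$ is the same for every pants in the universal cover of $M_n$. Hence $\pi_1(M_n)$ stabilizes a lattice. The index is finite because $M_n$ has finite volume.
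\end{proof}

\begin{lem}[The rank]\label{rank}
We have $r(M_n)\leq Rn+12$.
\end{lem}

\begin{proof}
Cut $M_n$ along the four inputs of the first module. It suffices to generate the group of the resulting connected manifold by $Rn+8$ elements.

Choose a base point on each cuff, and an arc across each annulus joining two base points. A \emph{rail} is a concatenation of consecutive arcs. A rail conjugates the fiber through one of its endpoints to the fiber through the other.

We build a connected graph whose vertices are base points and whose edges are paths in the manifold. A path is \emph{known} if it is homotopic, relative to its endpoints, to a path in the graph. A pants or a block is \emph{known} if all paths in it between base points are known. An edge to a new vertex is free, and an edge between existing vertices costs $1$. Once all blocks are known, the total cost bounds the rank. We use three rules.

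\begin{enumerate}
\item[(a)] \emph{Suppose that no base point of a tangle block is yet a vertex. Choose a rail from its labelled soft annulus to a known pants. At cost $1$, the block and the rail become known. For the same cost we may also obtain a chosen rail from the unlabelled annulus to a known pants.}

Indeed, the first rail is free, and it makes a conjugate of $v$ known. Paths in the block to its other base points are free. We pay either for $u$, or for the second rail, which makes a conjugate of $u$ known. In the latter case we choose the paths in the block so that the two conjugates form a basis.

\item[(b)] \emph{If both pants of a tangle block and the arc across its hard annulus are known, then the block is known.}

Indeed, the union of these surfaces is the four-punctured boundary sphere of a rational tangle, and its group surjects onto $\pi_1(G)$.

\item[(c)] \emph{If the inputs of a copy of $B$ and the arcs across its gaps are known, and no base point of its outputs is yet a vertex, then it becomes known at no cost.}

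Indeed, $B$ retracts to the graph $K_{3,3}$ dual to its prisms. The cores of the annuli at the four corners of a square are the four 4-cycles through the dual edge. Based at that square, they form a basis of $\pi_1(B)$. Take the square $\{1,2\}\times\{0,1\}$. Three consecutive sides of it lie in row $1$, column $0$ and row $2$, and the two corners between them lie in the gaps. So the union of the inputs and the gaps carries this basis. Paths to the base points of the outputs are free.
\end{enumerate}

\textit{A switch with known inputs costs $4$.} For each pair before $B'$, apply (a) to its second block. Use the $\alpha$-rail back across its first block, and the unlabelled rail across the adjacent gap of $B'$. The first block is then known by (b), and after this $B'$ is known by (c).

Treat each pair after $B'$ in the same way, but now take the unlabelled rail that runs back across its first block, then across $B'$ to the special output, and then across a gap of $B''$ to a working input. Once the pair is known, every arc of this rail other than the gap is known. So the arc across the gap is known too, and (c) applies to $B''$.

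\textit{A module with known inputs costs $R$.} Apply (a) to $b_0,u_1,\dots,u_9$ in order, using the rail along $Z$ back to the entrance for $b_0$, and back to the preceding source for the others. Do the same for $b_0',u_1',\dots,u_9'$ along $Z'$. Next apply (a) to
\[ b_1',\ b_1,\ b_2',\ b_2,\ \dots,\ b_9',\ b_9,\ u_0' \]
in order. The rail from $b_1'$ goes to $b_0$, and each later rail goes to the preceding block of this list. Finally apply (a) to $u_0$, with a rail to $b_0'$. These twenty rails lie in $K$ or $K'$, and we choose them to avoid $m_0$ and $m_0'$. All sources are now known, at cost $40$. The switches follow in order, at cost $4q$.

Each rail chosen along $Z$ or $Z'$ crosses exactly one sink, through its hard annulus. Hence all $m_i$ and $m_i'$ are known by (b). Now cut $K$ open at $m_0$. The rails between any two of $s_0,\dots,s_9$ are known, and each of $b_0,\dots,b_9$ is joined to some $s_j$ by a chosen rail. So the rails between any two sources along $K$ are known. These give the arcs across the hard annuli of the $d_i$, and (b) applies. The same argument along $K'$ gives the $d_i'$.

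To start, join the four inputs of the first module by free edges and pay $8$ for their groups. The total cost is $Rn+8$.
\end{proof}

\section{Sweepouts adapted to the blocks}\label{s:sweep}

In this section $M$ denotes $M_n$ with an outer collar $U=\partial M_n\times[0,1]$ attached. The collar is foliated by fibers, and meets the blocks along their annuli. We will count handles block by block, in the spirit of \cite{SS}.

\begin{definition}
An \emph{adapted sweepout} is an increasing family of compact submanifolds $Y_t\subset M$, $0\leq t\leq1$, with frontiers $\Sigma_t$, of the following kind. It starts with a thin collar of some of the boundary tori, possibly none, and ends with the complement of a thin collar of the others. Except at finitely many times, $\Sigma_t$ misses the pants, meets $U$ in a union of fibers, is transverse to the annuli, and moves by isotopy. No component of $\Sigma_t$ is a sphere or a torus contained in a block. At each exceptional time one of the following moves occurs.
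\begin{enumerate}
\item[(P)] $\Sigma_t$ crosses one whole pants.
\item[(A)] An annulus in $\Sigma_t$ is pushed across an annulus of a block, through a tangency along a fiber.
\item[(T)] A fibered solid torus in $U$ appears as a component of $Y_t$, or disappears as a component of its complement.
\item[(H$^+$)] Inside a block, a 1-handle is added to $Y_t$, or a genus two handlebody appears as a component of $Y_t$.
\item[(H$^-$)] Inside a block, a 2-handle is added to $Y_t$, or a genus two handlebody disappears as a component of its complement.
\end{enumerate}
\end{definition}

Taking complements and reversing time gives another adapted sweepout, with H$^+$ and H$^-$ exchanged.

\begin{prop}\label{exist}
There is an adapted sweepout with $g(M)-1$ moves of type \textup{H}$^+$ and $g(M)-1$ moves of type \textup{H}$^-$.
\end{prop}

\begin{proof}
Extend the pants across $U$ to a properly embedded incompressible surface $\mathcal P$. Take the decomposition of Theorem \ref{untel}. Isotope $F$, and then each $S_i$ using Theorem \ref{position}, to meet $\mathcal P$ in essential curves. For each compression body $C$, the surface $\mathcal P\cap C$ then consists of incompressible annuli and pairs of pants.

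We shrink $C$ from $\partial_+C$ toward $\partial_-C$. To each component we apply the first available operation from the following list.
\begin{enumerate}
\item If $C$ is a solid torus meeting $\mathcal P$ in one annulus, shrink it to the core of that annulus and delete it. If $C$ is a genus two handlebody missing $\mathcal P$, delete it.
\item If an annulus of $\mathcal P\cap C$ is parallel into $\partial_+C$, push $\partial_+C$ across an outermost such annulus.
\item If a pair of pants in $\mathcal P\cap C$ has a boundary compression to $\partial_+C$, push $\partial_+C$ across the disk. This passes through a saddle tangency and leaves annuli.
\item If $C$ is not a product, compress along a disk that misses $\mathcal P$ and is not a separating disk cutting off a solid torus.
\end{enumerate}

We check that the disk in (4) exists. Take a compressing disk meeting $\mathcal P$ minimally. If it meets $\mathcal P$, an outermost arc gives a boundary compression of an annulus, since (3) is unavailable. The result is a disk missing $\mathcal P$, and it is essential since (2) is unavailable. Suppose that our disk cuts off a solid torus. Any component of $\mathcal P\cap C$ in that solid torus is a longitudinal annulus, as a cuff is not a proper power. An outermost one would allow (2). So there is none, and we use a meridian disk of the solid torus instead.

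Every solid torus arising in this process meets $\mathcal P$, and is removed by (2) and (1). We therefore reach a product. An incompressible annulus or pair of pants in a product is a spanning annulus or is boundary compressible. So we apply (2) and (3) from both ends until only spanning annuli remain, and then sweep along these.

Run this process backward in each $V_i$ and forward in each $W_i$, in the order $V_1,W_1,V_2,\dots$. The levels meet a component $P$ of $\mathcal P$ in essential circles, apart from saddle tangencies. There is exactly one saddle because $\chi(P)=-1$. The singular curve through it is a figure eight spine of $P$. Near this spine $P$ is a graph over the level surface, so a small isotopy puts a neighborhood $P_0$ of the spine inside that level. The three annuli of $P-P_0$ remain foliated by level circles.

Now take the surfaces $P_0$ as the pants. Take $U$ to be a thin regular neighborhood of the union of $\partial M$ and these annuli, fibered by level circles and in general position. This decomposition is isotopic to the original one, and the sweepout is adapted to it.

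Only H-moves change the Euler characteristic of the levels, and each changes it by $2$. So the number of each type is $\frac12\big(\chi(F)-\sum\chi(S_i)\big)=g(M)-1$.
\end{proof}

\subsection{The sweepout inside a block}
Fix an adapted sweepout and a block $X$. A pants of $X$ is \emph{incoming} if $\Sigma_t$ crosses it into $X$, and \emph{outgoing} otherwise. Each component of $\Sigma_t\cap X$ is either an annulus parallel into an annulus of $X$, or has negative Euler characteristic. Components of the second kind are called \emph{large}.

An A-move creates or removes an annular component, cuts a component along a curve, or glues two boundary circles. We name four kinds of events at an annulus $A$ of $X$.
\begin{itemize}
\item A \emph{cut} is an A-move at $A$ that cuts a large component along a non-peripheral curve.
\item A \emph{join} is an A-move at $A$ that glues two boundary circles of large components.
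\item A \emph{touch} occurs for each annular component with boundary in $A$ that becomes part of a large component through an H$^+$-move.
\item A \emph{merge} occurs for each annular component with boundary in $A$ that is produced by an H$^-$-move.
\end{itemize}
All other A-moves change the large components only by proper isotopy. Reversing the sweepout exchanges cuts with joins, and touches with merges.

\begin{lem}\label{atleastone}
Every tangle block contains an \textup{H}-move. If it contains only one, then either the move is \textup{H}$^+$ and both pants are outgoing, or the move is \textup{H}$^-$ and both pants are incoming.
\end{lem}

\begin{proof}
Let $h^\pm$ be the numbers of H$^\pm$-moves in $X$, and let $k$ be the number of incoming pants. Since $\chi(\Sigma_t\cap X)$ starts and ends at zero, $h^+-h^-=1-k$. This proves the second statement.

If $h^+=h^-=0$, then $k=1$. The only large component is then a pair of pants with one boundary circle on each annulus. It admits no cut and no join. So the two pants of $X$ would be homotopic, which is impossible for distinct totally geodesic boundary components.
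\end{proof}

Call a tangle block \emph{tight} if it contains exactly one H-move. It is \emph{emitting} or \emph{absorbing} according as that move is H$^+$ or H$^-$. Call a copy of $B$ \emph{tight} if it contains no H-move.

\begin{lem}\label{local}
Let $X$ be a tight block.
\begin{enumerate}
\item Let $Q\subset X$ be a solid torus collar of an annulus of $X$, with frontier disjoint from $\Sigma_t$. Then $Q$ contains no large component.
\item If $X$ is a tangle block, there is no touch and no merge at its hard annulus.
\end{enumerate}
\end{lem}

\begin{proof}
By reversal, assume that $X$ is emitting or is a copy of $B$. Up to homotopy, moves other than H-moves change $Y_t\cap X$ only by adding a circle or a pants as a new component, or by attaching an annulus along two fibers. These operations are injective on fundamental groups. In an emitting block there are no large components before the H-move. Hence whenever a large component is present, every component of $Y_t\cap X$ is $\pi_1$-injective in $X$.

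(1) If $Q$ contained a large component, then $\chi(Y_t\cap Q)=\frac12\chi(\Sigma_t\cap Q)<0$. Some component of $Y_t\cap Q$ would have non-cyclic fundamental group. But the frontier of $Q$ is incompressible, so this group injects into $\pi_1(Q)=\mathbb{Z}$.

(2) Suppose that the hard annulus is touched. Before the H-move, $Y_t\cap X$ consists of solid tori parallel to annuli. So just after the move, the component $H$ containing the handle has a free fundamental group, with a conjugate of $e$ in a basis.

From then on, each join changes $\pi_1(H)$ by an HNN extension along two fibers. The other moves leave it unchanged, since they at most absorb a solid torus along a longitudinal annulus. In the end $H$ is all of $X$. If there is no join, then $\pi_1(X)/\langle\langle e\rangle\rangle\cong\mathbb{Z}$, contrary to (\ref{trefoil}).

Otherwise, let the last join be at the annulus $A$. The exponent sum of its stable letter is a nonzero homomorphism $\pi_1(X)\to\mathbb{Z}$ that vanishes on $e$ and on the core of $A$. The cores of two different annuli generate $H_1(X)$, so $A$ is the hard annulus. Killing $e$ then turns this HNN extension into a free product with a factor $\mathbb{Z}$. This again contradicts (\ref{trefoil}), because the trefoil group is non-abelian and has nontrivial center.
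\end{proof}

\subsection{The sweepout near a cusp}\label{ss:cusp}
Let $T$ be a boundary torus all of whose adjacent blocks are tight. At time $t$, enlarge the collar of $T$ to contain the solid tori across which the annular components are parallel into $T$. By Lemma \ref{local}(1), these contain no large component. So the enlarged collar is again a circle bundle over an annulus, in which $\Sigma_t$ is a union of fibers.

Let $\Omega_t$ be the image of $Y_t$ in the base annulus. The \emph{inner circle} of the base is the one facing the blocks. It is divided into arcs corresponding to the annuli of $T$. The endpoints of the frontier of $\Omega_t$ correspond to the boundary circles of large components. We call the components of $\Omega_t$ \emph{clusters}, and the components of its intersection with the inner circle \emph{feet}.

The A-moves that are neither cuts nor joins can be performed within the enlarged collar, and do not change this picture up to isotopy. The other events have the following effects.

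\begin{center}
\begin{tabular}{l|l|c}
event & effect on $\Omega_t$ & change in $\chi(\Omega_t)$\\ \hline
P-move & a foot grows from one arc into the next & $0$\\
cut & a new cluster appears, a disk with one foot & $+1$\\
touch & an existing cluster acquires a new foot & $0$\\
join & a bigon between adjacent feet of one cluster is filled & $0$\\
merge & a band is added between adjacent feet & $-1$\\
T-move & a disk appears, or a hole is filled & $+1$
\end{tabular}
\end{center}

For touches and merges we have used Lemma \ref{local}(1) once more: the handle lies outside the solid tori of parallelism, since otherwise a large component would lie in a collar. Note that \emph{distinct clusters can unite only through a merge}.

\begin{lem}\label{alternate}
Suppose in addition that $T$ has as many hard annuli as soft annuli. Then there is no cut or join at any annulus of $T$ that belongs to a copy of $B$. The tangle blocks along $T$ are alternately emitting and absorbing. Each hard annulus of an emitting block along $T$ has exactly one cut.
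\end{lem}

\begin{proof}
For an annulus $A$ of $T$, put
\[ w(A)=\#\text{touches}+\#\text{merges}-\#\text{cuts}-\#\text{joins}. \]
The set $\Omega_t$ has Euler characteristic zero at the start and at the end. So over all of $T$ there are at least as many merges as cuts. Cuts and touches each create two endpoints, while joins and merges each destroy two. So the excess of touches over joins equals the excess of merges over cuts. Therefore $\sum_A w(A)\geq0$.

If $A$ belongs to a copy of $B$, then $w(A)=-\#\text{cuts}-\#\text{joins}\leq0$. If $A$ belongs to an emitting block, then two endpoints leave it and none enter. Hence $\#\text{touches}+\#\text{cuts}-\#\text{joins}=1$, and
\[ w(A)=1-2\,\#\text{cuts}. \]
This is at most $1$. If $A$ is hard there is no touch, by Lemma \ref{local}(2), so there is a cut and $w(A)\leq-1$. By reversal, the same two bounds hold in absorbing blocks.

These bounds add up to zero, so all of them are equalities. This proves the first and third statements. An annulus of $B$ with no cut or join connects an incoming pants to an outgoing pants, and the second statement follows.
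\end{proof}

\section{Proof of the main theorem}\label{s:main}

In view of Lemmas \ref{arith} and \ref{rank}, only the genus bound remains. Take the sweepout of Proposition \ref{exist}. We claim that every module contains a block that is not tight. Given the claim, Lemma \ref{atleastone} shows that every module contains at least $2R+1$ H-moves. Hence
\[ 2\big(g(M_n)-1\big)\geq(2R+1)n, \]
as required. Suppose then that all blocks of some module are tight.\\

\textbf{Step 1}: \textit{We may assume that the sources along $K$ and $K'$ are emitting, and the sinks are absorbing.}

Each of the two tori has twenty hard and twenty soft annuli, so Lemma \ref{alternate} applies to both. After reversing the sweepout if necessary, $b_1$ is emitting. Since $b_1$ lies along both tori, the assertion follows by alternation. For a source $X$ along these tori, let $\tau(X)$ be the time of its H-move.\\

\textbf{Step 2}: \textit{There is a strictly increasing map $j\colon\{1,\dots,9\}\to\{0,\dots,9\}$ with $\tau(b_i)<\tau(s_{j(i)})$.}

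We use the picture of Section \ref{ss:cusp} for $K$. By Lemma \ref{local}(2), touches occur only at the $s_j$, and merges only at the $m_j$.

For $0\leq i\leq9$, the cut at $b_i$ creates a cluster at a time later than $\tau(b_i)$. At the end there is only one cluster, so each of these takes part in a merge. For $i\geq1$, let $\Omega^i$ be the cluster created at $b_i$, taken just before its first merge. It contains nothing created by another cut.

The sets $\Omega^i$ are pairwise disjoint. Indeed, suppose that $\Omega^i$ is taken no later than $\Omega^{i'}$. At the later time, $\Omega^i$ lies in a cluster that contains the disk created at $b_i$, and that cluster is not $\Omega^{i'}$.

The merge involves a foot of $\Omega^i$ at one of the sinks $m_0,\dots,m_9$. This foot did not come from a cut there, and there are no touches there. So it entered through a pants. By Lemma \ref{alternate}, it grew out of one of the two neighboring sources. That source is not $b_0$, whose foot comes from its own cut. It is therefore some $s_j$, and we set $j(i)=j$.

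When the first pants of an emitting block is crossed, its large components have total Euler characteristic $-2$, and one of them is parallel to that pants. Each annulus carries an even number of their boundary circles. So the other component is also a pair of pants with one circle on each annulus. Thus by that time there is a single foot at $s_j$, and it contains all the feet ever created there.

This foot lies in $\Omega^i$, which shows that $j$ is injective. It also contains nothing created by a cut at $s_j$, so it arose from touches at time $\tau(s_j)$. Since clusters unite only through merges, the cluster touched was the one created at $b_i$. Hence $\tau(b_i)<\tau(s_{j(i)})$.

Finally, $\Omega^i$ contains an arc from $b_i$ to $s_{j(i)}$ with both ends on the inner circle. These arcs are disjoint, so their endpoints do not interleave. The cyclic order along $K$ is $s_0,\dots,s_9,b_9,\dots,b_1$, and so $j$ is increasing.\\

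\textbf{Step 3}: \textit{The contradiction.}

The same argument along $K'$ gives an increasing map $j'$ with $\tau(b_i')<\tau(s'_{j'(i)})$. Each of the functions $i-j(i)$ and $i-j'(i)$ takes values in $\{0,1\}$ and changes value at most once. So both are constant on one of the three triples $\{1,2,3\}$, $\{4,5,6\}$, $\{7,8,9\}$. Write this triple as $\{a+1,a+2,a+3\}$. Let $\varepsilon$ and $\varepsilon'$ be the two constants, and let $\eta=\varepsilon+\varepsilon'\leq2$.

Recall that $s_i=b_i'$ and $s_i'=b_{\sigma(i)}$ for $i\geq1$, and that $\sigma$ reverses each triple. For $1+\eta\leq i\leq3$ we obtain
\[ \tau(b_{a+i})<\tau(b'_{a+i-\varepsilon})<\tau(b_{\sigma(a+i-\eta)})=\tau(b_{a+4+\eta-i}). \]
The map $i\mapsto4+\eta-i$ preserves the nonempty set $\{1+\eta,\dots,3\}$. Choosing $i$ in this set with $\tau(b_{a+i})$ largest gives a contradiction. This proves the claim, and with it the main theorem. \qed

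\section{Further questions}

\textbf{Closed manifolds}: Every essential simple closed curve in a thrice-punctured sphere is peripheral, and this is what confined the sweepout to a planar picture. Closed totally geodesic surfaces give no such control.

\begin{question}
Is there a closed arithmetic hyperbolic 3-manifold with $r<g$?
\end{question}

By \cite{Ze}, there are at most finitely many of each rank.\\

\textbf{Other commensurability classes}: The two labels in our construction correspond to the two primes of $\mathbb{Q}(\sqrt{-7})$ above $2$.

\begin{question}
Does every cusped arithmetic hyperbolic 3-manifold have a finite cover with $r<g$? Can the cover be taken to be a congruence cover?
\end{question}

\end{document}
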